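\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\DeclarePairedDelimiter\abs{\lvert}{\rvert}
\DeclarePairedDelimiter\norm{\lVert}{\rVert}
\DeclarePairedDelimiter\ip{\langle}{\rangle}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\En}{\mathcal{E}}
\numberwithin{equation}{section}

\begin{document}
\title[Regular simplices and uniform exponential bounds]{Regular Simplices and Uniform Exponential Bounds in Euclidean Ramsey Theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that there is an absolute constant $c>0$ such that, for large $n$, every coloring of $\R^n$ with at most $(1+c)^n$ colors contains a monochromatic regular unit simplex with $\lfloor n^{1/50}\rfloor$ vertices. Thus the exponential rate in the theorem of Frankl and R\"odl does not decay as a regular simplex grows, whereas the earlier bounds for $k$ vertices have base $1+O(1/k)$. The result follows from an equally uniform forbidden distance theorem for the discrete cube. We also prove an upper bound for all spherical sets. It shows that this uniformity fails for general simplices, and it bounds the chromatic number of $\R^n$ by $(3\sqrt3/2+o(1))^n$.
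\end{abstract}

\maketitle

\section{Introduction}

For a finite Euclidean set $X$, let $\chi(\R^n,X)$ be the least number of colors in a coloring of $\R^n$ with no monochromatic isometric copy of $X$. In the terminology of Erd\H{o}s, Graham, Montgomery, Rothschild, Spencer and Straus \cite{EGMRSS}, the set $X$ is \emph{Ramsey} when $\chi(\R^n,X)$ tends to infinity with $n$. Frankl and R\"odl \cite{FR90} proved that simplices, that is, affinely independent sets, are Ramsey. K\v{r}\'{\i}\v{z} \cite{Kriz} proved the same for sets on which a solvable group of isometries acts transitively. Karamanlis \cite{Kar} deduced the first theorem from the second by embedding every simplex into a product of regular polygons. Very recently, P\'alv\"olgyi \cite{Pal} found a spherical set which is not Ramsey, and a preprint of OpenAI \cite{OAI} gave an algebraic characterization of the Ramsey sets.

The quantitative side of the theory is much less understood. As noted in \cite{Kar}, the route through K\v{r}\'{\i}\v{z}'s theorem loses an important part of the conclusion of \cite{FR90}: every simplex $X$ is \emph{exponentially Ramsey}, meaning that $\chi(\R^n,X)\geq(1+\varepsilon)^n$ for some $\varepsilon=\varepsilon(X)>0$ and all large $n$. The order of magnitude of the best $\varepsilon(X)$ has been unclear even for the regular simplex $\Delta_k$ with $k$ vertices and unit edges.

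For $k=2$ this is the problem of the chromatic number of $\R^n$. The classical bounds are $(1.239\ldots+o(1))^n$ from below, by Raigorodskii's refinement \cite{Rai} of the Frankl--Wilson method \cite{FW}, and $(3+o(1))^n$ from above, by Larman and Rogers \cite{LR}. For fixed $k\geq3$, following work of Sagdeev \cite{Sag} and Naslund \cite{Nas} among others, the best bounds known to us are
\begin{equation}\label{eq:known}
\Bigl((1.239\ldots)^{1/k}+o(1)\Bigr)^n\leq\chi(\R^n,\Delta_k)\leq\Bigl(1+\sqrt{\tfrac{2k}{k-1}}+o(1)\Bigr)^n.
\end{equation}
The lower bound is due to Kupavskii, Sagdeev and Zakharov \cite{KSZ} and the upper bound to Prosanov \cite{Pro}. As $k$ grows, the base on the left tends to $1$, while the base on the right stays above $1+\sqrt2$. So \eqref{eq:known} leaves open whether large regular simplices can be avoided at an arbitrarily small exponential cost. Our main result says that they cannot.

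\begin{thm}\label{thm:main}
There is an absolute constant $c>0$ such that, for all sufficiently large $n$ and all $2\leq k\leq n^{1/50}$,
\[
\chi(\R^n,\Delta_k)>(1+c)^n.
\]
\end{thm}

In particular, $r$ colors force a monochromatic $\Delta_k$ in dimension $O(\log r+k^{50})$, whereas the lower bound in \eqref{eq:known} corresponds to dimension $k\log r$. Once $\log r\geq k^{50}$, the least such dimension is $\Theta(\log r)$ with absolute constants. We derive Theorem \ref{thm:main} from a density theorem for the Hamming distance $d_H$.

\begin{thm}\label{thm:cube}
For every $0<\gamma<1/4$ there is $\varepsilon>0$ such that the following holds for all sufficiently large $n$. Let $F\subseteq\{0,1\}^n$ with $\abs F\geq(2-\varepsilon)^n$, let $2\leq k\leq n^{1/50}$, and let $\gamma n\leq d\leq(\frac12-\gamma)n$. If $(d_{ij})_{1\leq i<j\leq k}$ are even integers with $\sum_{i<j}\abs{d_{ij}-d}\leq\varepsilon n$, then there are $x_1,\dots,x_k\in F$ such that $d_H(x_i,x_j)=d_{ij}$ for all $i<j$.
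\end{thm}

Theorem \ref{thm:main} follows by taking $\gamma=1/5$, an even $d\in[n/5,3n/10]$ and $d_{ij}=d$, and passing to the largest color class of $d^{-1/2}\{0,1\}^n$. In the same way one constant serves for all simplices whose squared edge lengths $\alpha_{ij}^2$ are rational and satisfy $\sum_{i<j}\abs{\alpha_{ij}^2-1}\leq\varepsilon$. This condition is of the same type as the one defining the almost regular simplices of \cite{Kar}.

With $\varepsilon$ depending on $k$, statements like Theorem \ref{thm:cube} go back to \cite{FR87}. At $d=n/2$ such a dependence is unavoidable. Indeed, the points of $\{-1,1\}^n$ with coordinate sum greater than $n/\sqrt k$ have density $e^{-O(n/k)}$, and by Bessel's inequality no $k$ of them are pairwise orthogonal. Theorem \ref{thm:cube} also applies to the problem of Erd\H{o}s and Szemer\'edi \cite{ES} on weak $\Delta$-systems, that is, families of sets whose pairwise intersections have the same size. Restricting to sets of one cardinality, we see that for an absolute $\varepsilon>0$ and large $n$, any $(2-\varepsilon)^n$ subsets of an $n$-element set contain a weak $\Delta$-system with $\lfloor n^{1/50}\rfloor$ members. In the bounds of \cite{FR87,KSZ} the saving tends to zero with the number of members.

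Our last theorem goes in the opposite direction.

\begin{defn}
Let $X$ be a finite spherical set with $\abs X\geq2$. We write $\rho(X)$ for the least radius of a sphere passing through all its points. We write $\ell(X)$ for the least $\ell$ such that the graph joining points of $X$ at distance at most $\ell$ is connected. For $\sigma>0$ we set
\[
\beta(\sigma)=\max_{0\leq\theta\leq\pi}(\sigma\sin\theta+\sin2\theta)<1+\sigma.
\]
\end{defn}

\begin{thm}\label{thm:upper}
Every finite spherical set $X$ with $\abs X\geq 2$ satisfies
\[
\chi(\R^n,X)\leq\bigl(\beta(\ell(X)/\rho(X))+o(1)\bigr)^n.
\]
In particular, the chromatic number of $\R^n$ is at most $(3\sqrt3/2+o(1))^n=(2.598\ldots+o(1))^n$.
\end{thm}

This lowers the base on the right of \eqref{eq:known} for every $k$, to less than $2.1$ when $k$ is large. For the simplex $\{0,e_1,\dots,e_k\}$ it gives a base below $1+2/\sqrt k$. Hence Theorem \ref{thm:main} does not extend to all simplices, even to those with edges of lengths $1$ and $\sqrt2$ only. We are not aware of an earlier improvement of the base $3$ of \cite{LR}, although the argument is short enough that it may have been noticed elsewhere.

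We have not optimized the exponent $1/50$ or computed $c$. We do not know whether Theorem \ref{thm:main} remains true with $k$ linear in $n$.

\section{Notation}

We set $[n]=\{1,\dots,n\}$ and $Q=\{-1,1\}^n$, and $\norm\cdot$ is the Euclidean norm. On $Q$ we have $\ip{x,y}=n-2d_H(x,y)$. A point of $Q$ is \emph{even} if the product of its coordinates is $1$. Any two even points satisfy $\ip{x,y}\equiv n\pmod4$.

A \emph{measure} is always a probability measure on a finite set, and $\mu|A$ denotes $\mu$ conditioned on $A$. The relative entropy is $\KL(\nu\|\mu)=\sum_x\nu(x)\log(\nu(x)/\mu(x))\geq0$, so that $\KL(\mu|A\,\|\,\mu)=-\log\mu(A)$. We shall use the standard inequality
\begin{equation}\label{eq:DV}
\int f\,d\nu\leq\KL(\nu\|\mu)+\log\int e^f\,d\mu,
\end{equation}
in which equality holds exactly when $\nu$ is proportional to $e^f\mu$.

For a measure $\mu$ on $Q$, we write $a(\mu)\in\R^n$ for its mean, $\Sigma(\mu)$ for its covariance matrix, and $D(\mu)$ for its relative entropy with respect to the uniform measure on $Q$. Whenever a pair of measures $\mu,\nu$ on $Q$ is under discussion, $a$ and $b$ are their means, $x$ and $y$ are independent samples from them, and
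\[
R=\ip{x,y}-\ip{a,b},\qquad T=\ip{x-a,y-b}.
\]
We call $\ip{a,b}$ the \emph{overlap} of the pair. Implied constants are absolute unless a subscript says otherwise, and $n$ is assumed large in terms of the fixed parameters.

\section{The proof of Theorem \ref{thm:cube}}

As in \cite{FR90} and \cite{Kar}, we first find an approximate copy and then make it exact. Those proofs make the correction on additional coordinates, which we cannot afford. Instead, the vertices of our approximate copy are $k$ measures on $F$, each of which remains spread over almost all directions.

The proof has four steps. The first shows that spread measures arise as the minimizers of an energy. In the second we drive many spread measures with a common random noise, so that their overlaps increase slowly, and we stop when they are all near the target. The third step is a local limit theorem for the inner product. In the fourth we choose the $k$ points one at a time, and after each choice we minimize an energy again. This restores spreadness with the \emph{same} parameter, which is why no constant deteriorates with $k$.

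Some ingredients have precedents. The link between subgaussian bounds and relative entropy is that of Bobkov and G\"otze \cite{BG}. The decomposition of measures and the random tilts are in the spirit of Eldan \cite{Eld} and of Chen and Eldan \cite{CE}. A related spectral treatment of exact inner products appears in Klartag and Regev \cite{KR}. We do not use any result of these papers.

\subsection{Every measure is a mixture of spread measures}

\begin{defn}
Let $K\geq0$. A measure $\mu$ on $Q$ is \emph{$K$-spread} if
\[
\int e^{\ip{v,x-a(\mu)}}\,d\mu(x)\leq e^{(1+K)\norm v^2/2}\qquad\text{for every }v\in\R^n.
\]
\end{defn}

If $\mu$ is $K$-spread, then $\Sigma(\mu)\preceq(1+K)I$. Moreover, \eqref{eq:DV} applied to linear functions gives
\begin{equation}\label{eq:transport}
\norm{a(\nu)-a(\mu)}^2\leq(2+2K)\KL(\nu\|\mu)\qquad\text{for every }\nu.
\end{equation}
The uniform measure is $0$-spread, so $\norm{a(\nu)}^2\leq2D(\nu)$ for every $\nu$. All other spread measures in this paper come from the next lemma. Its useful feature is that the function $h$ is arbitrary.

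\begin{lem}\label{lem:gibbs}
Let $\pi$ be a measure with support $\Omega$, let $Y:\Omega\to\R^p$ and $h:\Omega\to\R$, and let $\kappa>0$. Suppose that $\mu$ minimizes
\[
J(\nu)=\KL(\nu\|\pi)+\int h\,d\nu-\frac\kappa2\norm*{\int Y\,d\nu}^2
\]
over the measures on $\Omega$, and put $\bar Y=\int Y\,d\mu$. Then:
\begin{enumerate}
\item[(a)] $\mu$ is proportional to $e^{\kappa\ip{\bar Y,Y}-h}\pi$;
\item[(b)] $J(\nu)\leq J(\mu)+\KL(\nu\|\mu)$ for every measure $\nu$ on $\Omega$;
\item[(c)] $\int e^{\ip{v,Y-\bar Y}}\,d\mu\leq e^{\norm v^2/(2\kappa)}$ for every $v\in\R^p$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\mu^*$ be the measure described in (a), and put $u(\nu)=\int Y\,d\nu-\bar Y$. Expanding the square gives
\[
J(\nu)=\KL(\nu\|\mu^*)-\tfrac\kappa2\norm{u(\nu)}^2+\text{const}.
\]
Since $u(\mu)=0$ and $J(\mu)\leq J(\mu^*)$, we must have $\mu=\mu^*$. Therefore
\[
0\leq J(\nu)-J(\mu)=\KL(\nu\|\mu)-\tfrac\kappa2\norm{u(\nu)}^2,
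\]
which proves (a) and (b). Now let $\nu$ be proportional to $e^{\ip{v,Y}}\mu$. The logarithm of the integral in (c) equals $\ip{v,u(\nu)}-\KL(\nu\|\mu)$. This is at most $\ip{v,u(\nu)}-\frac\kappa2\norm{u(\nu)}^2\leq\norm v^2/(2\kappa)$.
\end{proof}

For $0<K\leq1$ we define the \emph{energy} of a measure on $Q$ by
\[
\En_K(\mu)=D(\mu)-\frac{\norm{a(\mu)}^2}{2+2K}.
\]
Since $\norm{a(\mu)}^2\leq2D(\mu)$, we have
\begin{equation}\label{eq:coercive}
\En_K(\mu)\geq\tfrac K2D(\mu)\geq0.
\end{equation}

\begin{lem}\label{lem:decomp}
Every measure $\mu$ on $Q$ is a finite convex combination $\sum_zp_z\mu_z$ of $K$-spread measures with $\sum_zp_z\En_K(\mu_z)\leq\En_K(\mu)$.
\end{lem}

\begin{proof}
Consider the simplex of measures on $\supp\mu$. The function $\En_K$ is continuous there. By Carath\'eodory's theorem, its lower convex envelope at $\mu$ equals $\sum_zp_z\En_K(\mu_z)$ for some finite convex combination $\mu=\sum_zp_z\mu_z$ with all $p_z>0$. This value is at most $\En_K(\mu)$.

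As $\mu$ is in the relative interior of the simplex, there is an affine function $A\leq\En_K$ which agrees with the envelope at $\mu$. Then $\sum_zp_z(\En_K-A)(\mu_z)=0$, so each $\mu_z$ minimizes $\En_K-A$. Lemma \ref{lem:gibbs}(c), with $Y(x)=x$ and $\kappa=1/(1+K)$, shows that $\mu_z$ is $K$-spread.
\end{proof}

We next collect some estimates for pairs of spread measures.

\begin{lem}\label{lem:pair}
There is an absolute constant $C_0$ such that all $1$-spread measures $\mu,\nu$ have the following properties.
\begin{enumerate}
\item[(a)] For real $\lambda$, both $\E e^{\lambda R}$ and $\E e^{\lambda T}$ are at most $e^{4\lambda^2n}$. Also,
\[
\E\bigl[\abs TR^2e^{\abs R/\sqrt n}\bigr]\leq\tfrac12C_0n^{3/2}.
\]
\item[(b)] We have $\E R=\E T=0$ and $\E RT=\E T^2\leq2n$. If $\mu,\nu$ are $\frac1{10}$-spread and $D(\mu),D(\nu)\leq n/20$, then $\E T^2\geq n/2$.
\item[(c)] If $L\geq1$ and $\mu(A),\nu(B)\geq e^{-L}$, then the mean of $\abs R$ with respect to $(\mu|A)\otimes(\nu|B)$ is at most $7\sqrt{Ln}$.
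\end{enumerate}
\end{lem}

\begin{proof}
Write $R=\ip{x-a,y}+\ip{a,y-b}$. Integrating first in $x$ and then in $y$ gives $\E e^{\lambda R}\leq e^{2\lambda^2n}$. The bound for $T$ follows in the same way from $\norm{y-b}^2\leq4n$. H\"older's inequality completes the proof of (a).

The identities in (b) follow from $R=T+\ip{x-a,b}+\ip{a,y-b}$ and independence. We have $\E T^2=\tr(\Sigma(\mu)\Sigma(\nu))$ and $\tr\Sigma(\mu)=n-\norm a^2$, which gives the upper bound. If both measures are $K$-spread, then the positive semidefinite matrices $(1+K)I-\Sigma(\mu)$ and $(1+K)I-\Sigma(\nu)$ have a product with nonnegative trace. Hence
\[
\E T^2\geq(1-K^2)n-(1+K)(\norm a^2+\norm b^2).
\]
The right side exceeds $n/2$ when $K=1/10$ and $\norm a^2,\norm b^2\leq n/10$.

For (c), apply \eqref{eq:DV} to $\lambda\abs R$ with $\lambda=\sqrt{L/n}$. The mean of $\lambda\abs R$ is at most $2L+\log2+4\lambda^2n\leq7L$.
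\end{proof}

Finally we introduce the perturbation which moves the overlap. For $l\in[n]$ and $w\in\{-1,1\}$, the \emph{tilt} of $\mu$ is the measure
\[
\mu^{l,w}(x)=\Bigl(1+\frac w2\bigl(x_l-a(\mu)_l\bigr)\Bigr)\mu(x).
\]

\begin{lem}\label{lem:tilt}
Let $\E_{l,w}$ denote the average over $l\in[n]$ and $w\in\{-1,1\}$. For all measures $\mu,\nu$ on $Q$,
\[
\E_{l,w}\,\mu^{l,w}=\mu,\qquad
\E_{l,w}\,\mu^{l,w}\otimes\nu^{l,\pm w}=\Bigl(1\pm\frac T{4n}\Bigr)\mu\otimes\nu.
\]
Moreover, let $B(\mu)=\KL(\mu\|\pi)-\kappa\norm{a(\mu)-v}^2$, where $\supp\mu\subseteq\supp\pi$, $\kappa\geq0$ and $v\in\R^n$. Then $\E_{l,w}B(\mu^{l,w})\leq B(\mu)+1/4$.
\end{lem}

\begin{proof}
The two identities follow by expanding. By the first one,
\[
\E_{l,w}\KL(\mu^{l,w}\|\pi)=\KL(\mu\|\pi)+\E_{l,w}\KL(\mu^{l,w}\|\mu).
\]
Since $\log t\leq t-1$, we have $\KL(\mu^{l,w}\|\mu)\leq\frac14\operatorname{Var}_\mu(x_l)\leq\frac14$. The second term of $B$ is concave in $\mu$, so it does not increase on average.
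\end{proof}

\subsection{Dense sets carry spread measures with nearly equal overlaps}

The constants in the following proposition do not depend on $k$.

\begin{prop}\label{prop:approx}
Fix $0<K\leq1/10$ and $0<q\leq K^2/200$. Let $F\subseteq Q$ with $\abs F\geq e^{-Kqn/8}2^n$, and let $2\leq k\leq n$. Then there are $K$-spread measures $\mu_1,\dots,\mu_k$ on $F$ such that $D(\mu_i)\leq Kn/5$ for all $i$, and
\[
\abs*{\ip{a(\mu_i),a(\mu_j)}-qn}\leq5n^{15/16}\qquad\text{for all }i\neq j.
\]
\end{prop}

\begin{proof}
Write $\En=\En_K$, and let $\mu^0$ minimize $\En$ among the measures on $F$. It is $K$-spread by Lemma \ref{lem:gibbs}. Comparison with the uniform measure on $F$ gives $\En(\mu^0)\leq Kqn/8$. By \eqref{eq:coercive}, it follows that $\norm{a(\mu^0)}^2\leq qn/2$.

\smallskip\noindent\emph{A random path.}
Fix a decomposition as in Lemma \ref{lem:decomp} for every measure. Put $N=\lceil16qn\rceil$, and let the \emph{noise} $\omega=(l_t,w_t)_{0\leq t<N}$ consist of independent uniform elements of $[n]\times\{-1,1\}$. Given $\mu^t$, decompose its tilt by $(l_t,w_t)$, and let $\mu^{t+1}$ be one of the pieces, chosen with probability equal to its weight. This defines a random \emph{path} $(\mu^0,\dots,\mu^N)$ of $K$-spread measures on $F$, with finitely many possible values. Let $P_\omega$ be its law given the noise.

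By Lemmas \ref{lem:decomp} and \ref{lem:tilt}, the sequence $\En(\mu^t)+(N-t)/4$ is a nonnegative supermartingale. Its initial value is at most $5qn$. Call a path \emph{good} if $\En(\mu^t)\leq20qn$ for every $t$. By the maximal inequality, the path is good with probability at least $3/4$. Along a good path, \eqref{eq:coercive} gives $D(\mu^t)\leq Kn/5$.

\smallskip\noindent\emph{Two paths with the same noise.}
Let $(\mu^t)$ and $(\nu^t)$ be independent samples from $P_\omega$, with $\omega$ random. Put
\[
X_t=\ip{a(\mu^t),a(\nu^t)},\qquad
\delta_t=\frac{\tr(\Sigma(\mu^t)\Sigma(\nu^t))}{4n},\qquad
A_t=X_0+\sum_{u<t}\delta_u.
\]
By Lemma \ref{lem:pair}(b) we have $0\leq\delta_t\leq1/2$, and $\delta_t\geq1/8$ when both paths are good. We claim that
\begin{equation}\label{eq:track}
\abs{X_t-A_t}\leq n^{15/16}\qquad\text{for all }t\leq N
\end{equation}
except with probability at most $\exp(-n^{0.26})$.

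To prove this, let $\lambda=\pm n^{-2/3}$ and
\[
Z_t=\int e^{\lambda(\ip{x,y}-A_t)}\,d\mu^t(x)\,d\nu^t(y).
\]
Condition on the history up to time $t$, and let $R,T$ refer to the pair $\mu^t,\nu^t$. The two pieces at the next step are chosen independently. So, by Lemma \ref{lem:tilt}, the conditional mean of $\mu^{t+1}\otimes\nu^{t+1}$ is $(1+T/4n)\,\mu^t\otimes\nu^t$. The conditional mean of $Z_{t+1}$ is therefore
\[
Z_t\,e^{-\lambda\delta_t}\Bigl(1+\frac{\E[Te^{\lambda R}]}{4n\,\E e^{\lambda R}}\Bigr).
\]
Lemma \ref{lem:pair} gives $\E[Te^{\lambda R}]=4n\lambda\delta_t+O(\lambda^2n^{3/2})$ and $\E e^{\lambda R}=1+O(\lambda^2n)$. Hence the conditional mean is at most $Z_t\exp(O(\lambda^2\sqrt n))$. Since $Z_0\leq e^{4\lambda^2n}$, the mean of $Z_t$ is at most $\exp(O(n^{1/6}))$ for all $t\leq N$.

By Jensen's inequality, $Z_t\geq e^{\lambda(X_t-A_t)}$. Markov's inequality now shows that \eqref{eq:track} fails with probability at most $2n\exp(O(n^{1/6})-n^{13/48})$. As $13/48>0.26$, the claim follows.

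By two more applications of Markov's inequality, we can fix a noise $\omega$ such that a $P_\omega$-random path is good with probability at least $1/2$, and \eqref{eq:track} fails with $P_\omega\otimes P_\omega$-probability at most $3\exp(-n^{0.26})$.

\smallskip\noindent\emph{Making the overlaps equal.}
Different pairs of paths may have overlaps growing at different speeds. We remove this difficulty by reweighting the paths. Choose times $0=t_0<t_1<\dots<t_m=N$ with gaps at most $n^{15/16}$ and with $m\leq n^{1/16}$. To each path attach the vector
\[
Y=\bigl(a(\mu^{t_1}),\dots,a(\mu^{t_m})\bigr)\in\R^{mn},\qquad\norm Y^2\leq mn.
\]
Apply Lemma \ref{lem:gibbs} with $h=0$, with $\kappa=n^{-13/16}$, and with $\pi$ equal to $P_\omega$ conditioned on the good paths. Let $P$ be the minimizer. By part (a),
\[
P\leq e^{2\kappa mn}\pi\leq2\exp(2n^{1/4})P_\omega.
\]
Thus \eqref{eq:track} fails with $P\otimes P$-probability at most $12\exp(4n^{1/4}-n^{0.26})$.

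For $s\in[m]$, let $b_s$ be the $P$-mean of $a(\mu^{t_s})$. For two independent samples from $P$,
\[
X_{t_s}-\norm{b_s}^2=\ip{a(\mu^{t_s})-b_s,a(\nu^{t_s})}+\ip{b_s,a(\nu^{t_s})-b_s}.
\]
By Lemma \ref{lem:gibbs}(c), the moment generating function of this quantity at any real $\lambda$ is at most $e^{\lambda^2n/\kappa}$. Consequently
\begin{equation}\label{eq:equal}
\abs*{X_{t_s}-\norm{b_s}^2}\leq n^{15/16}\qquad\text{for all }s\in[m]
\end{equation}
except with probability at most $2m\exp(-n^{1/16}/4)$.

Draw $k$ independent paths from $P$. They are all good, and with positive probability every pair of them satisfies \eqref{eq:track} and \eqref{eq:equal}. Fix such an outcome and consider the first two paths. We have $X_0\leq qn/2$ and $X_N\geq N/8-n^{15/16}\geq qn$. By \eqref{eq:track}, consecutive values $X_{t_s}$ differ by at most $3n^{15/16}$. Hence $\abs{X_{t_s}-qn}\leq3n^{15/16}$ for some $s\in[m]$. By \eqref{eq:equal}, the $k$ measures at time $t_s$ have the required properties.
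\end{proof}

\subsection{Tame measures realize every inner product near their overlap}

\begin{defn}
A measure $\mu$ on $Q$ is \emph{$K$-tame} if it is $K$-spread, is supported on even points, and satisfies $\mu(x)\leq e^{Kn}2^{-n}$ for all $x$.
\end{defn}

A $K$-tame measure has $D(\mu)\leq Kn$ and $\norm{a(\mu)}^2\leq2Kn$. In the next lemma $C_0$ is the constant of Lemma \ref{lem:pair}.

\begin{lem}\label{lem:llt}
There is an absolute constant $0<K_0\leq1/20$ with the following property. Let $\mu,\nu$ be $K_0$-tame, and let $s\equiv n\pmod4$ be an integer with $\abs{s-\ip{a,b}}\leq C_0\sqrt n$. Then $\PP(\ip{x,y}=s)\geq1/n$.
\end{lem}

\begin{proof}
Write $K_0=\eta^2$, where $\eta>0$ is a small constant to be chosen, and put $\varphi(t)=\E e^{itR}$. Since $\ip{x,y}-s$ is always divisible by $4$,
\begin{equation}\label{eq:inversion}
\PP(\ip{x,y}=s)=\frac2\pi\int_{-\pi/4}^{\pi/4}\varphi(t)e^{-it(s-\ip{a,b})}\,dt.
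\end{equation}
We first show that
\begin{equation}\label{eq:decay}
\abs{\varphi(t)}\leq e^{-t^2n/4}\qquad\text{for }\abs t\leq\pi/4.
\end{equation}
By symmetry we may assume $t>0$.

The matrix $(e^{it\ip{x,y}})_{x,y\in Q}$ is the $n$th tensor power of a normal $2\times2$ matrix with eigenvalues $2\cos t$ and $2i\sin t$. So its operator norm is $(2\cos t)^n$. The squared $\ell_2$-norms of $\mu$ and $\nu$ are at most $e^{\eta^2n}2^{-n}$. Hence $\abs{\varphi(t)}\leq e^{\eta^2n-t^2n/2}$, which proves \eqref{eq:decay} for $t\geq2\eta$.

Now let $t\leq2\eta$. We use Mehler's formula \cite[18.18.28]{DLMF}. If $(H_\alpha)$ are the Hermite polynomials on $\R^n$, orthonormal for the standard Gaussian measure, then for complex $\abs z<1$
\begin{align*}
M_z(u,v)&:=\sum_\alpha z^{\abs\alpha}H_\alpha(u)H_\alpha(v)\\
&=(1-z^2)^{-n/2}\exp\Bigl(\frac{2z\ip{u,v}-z^2(\norm u^2+\norm v^2)}{2(1-z^2)}\Bigr),
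\end{align*}
and the series converges absolutely. Choose $0<r<1$ with $t=r/(1+r^2)$, so that $r=t(1+O(\eta^2))$. Put $\tilde x=x-a$ and $\tilde y=y-b$. Both $\norm{\tilde x}^2$ and $\norm{\tilde y}^2$ are always $n(1+O(\eta))$. Taking $z=ir$, we obtain
\begin{equation}\label{eq:factor}
e^{itT}=g(\tilde x)g(\tilde y)M_{ir}(\tilde x,\tilde y),\qquad
g(u)=(1+r^2)^{n/4}\exp\Bigl(-\frac{r^2\norm u^2}{2+2r^2}\Bigr).
\end{equation}
Here $\log g(\tilde x)$ and $\log g(\tilde y)$ are both $-t^2n/4+O(\eta t^2n)$.

Let $\tilde x'$ be an independent copy of $\tilde x$. Define
\[
m_\mu=\E M_r(\tilde x,\tilde x')=\sum_\alpha r^{\abs\alpha}\bigl(\E H_\alpha(\tilde x)\bigr)^2\geq1,
\]
and define $m_\nu$ likewise. We bound $m_\mu$ by the closed formula for $M_r$, using spreadness for the factor $\exp(r\ip{\tilde x,\tilde x'}/(1-r^2))$. This gives
\[
\log m_\mu\leq\tfrac12r^2n-r^2n+\tfrac12r^2n+O(\eta r^2n)=O(\eta t^2n),
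\]
and the same bound holds for $m_\nu$. Since $M_r>0$, every complex function $f$ satisfies
\[
\sum_\alpha r^{\abs\alpha}\abs{\E f(x)H_\alpha(\tilde x)}^2=\E f(x)\overline{f(x')}M_r(\tilde x,\tilde x')\leq\norm f_\infty^2m_\mu.
\]
Hence, by the Cauchy--Schwarz inequality in $\alpha$,
\begin{equation}\label{eq:bilinear}
\abs*{\E f_1(x)f_2(y)M_{ir}(\tilde x,\tilde y)}\leq\norm{f_1}_\infty\norm{f_2}_\infty\sqrt{m_\mu m_\nu}.
\end{equation}
Take $f_1(x)=e^{it\ip{\tilde x,b}}g(\tilde x)$ and $f_2(y)=e^{it\ip{a,\tilde y}}g(\tilde y)$. We get $\abs{\varphi(t)}\leq\exp(-t^2n/2+O(\eta t^2n))$, which completes the proof of \eqref{eq:decay} when $\eta$ is small.

Next fix $L\geq1$, and let $t=\tau/\sqrt n$ with $0<\tau\leq L$. Since $\Sigma(\mu),\Sigma(\nu)\preceq2I$, we have $\E\abs{R-T}=O(\eta\sqrt n)$. So $\varphi(t)=\E e^{itT}+O_L(\eta)$. In \eqref{eq:factor}, both values of $g$ are $e^{-\tau^2/4}+O_L(\eta)$, and $m_\mu,m_\nu=1+O_L(\eta)$. Thus \eqref{eq:bilinear} gives
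\[
\E e^{itT}=e^{-\tau^2/2}\,\E M_{ir}(\tilde x,\tilde y)+O_L(\eta).
\]
By the Cauchy--Schwarz inequality over $\alpha\neq0$,
\[
\abs{\E M_{ir}(\tilde x,\tilde y)-1}\leq\sqrt{(m_\mu-1)(m_\nu-1)}=O_L(\eta).
\]
Therefore $\varphi(\tau/\sqrt n)=e^{-\tau^2/2}+O_L(\eta)$ for $\abs\tau\leq L$.

Put $u=(s-\ip{a,b})/\sqrt n$, so that $\abs u\leq C_0$. Inserting the last estimate and \eqref{eq:decay} into \eqref{eq:inversion} yields
\[
\frac{\pi\sqrt n}2\,\PP(\ip{x,y}=s)=\sqrt{2\pi}\,e^{-u^2/2}+O\bigl(e^{-L^2/4}\bigr)+O_L(\eta).
\]
Choosing first $L$ large and then $\eta$ small makes the right side at least $e^{-C_0^2/2}$. The lemma follows for large $n$.
\end{proof}

\subsection{Approximate copies can be made exact}

Lemma \ref{lem:llt} needs an overlap within $O(\sqrt n)$ of the target, and Proposition \ref{prop:approx} gives much less. Also, conditioning on an inner product may destroy spreadness. One minimization repairs both defects.

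Let $0<K\leq1/40$, and let $\mu_1,\dots,\mu_k$ be $K$-spread measures. For each $i$ let $A_i\subseteq\supp\mu_i$ be a nonempty set of even points on which $\mu_i\leq e^{Kn}2^{-n}$. Let $s_{ij}=s_{ji}$ be real numbers. For measures $\nu_i$ on $A_i$, define
\begin{align*}
B_i(\nu_i)&=\KL(\nu_i\|\mu_i)-\frac{\norm{a(\nu_i)-a(\mu_i)}^2}{2+4K},\\
G(\nu_1,\dots,\nu_k)&=\sum_iB_i(\nu_i)+8\sum_{i<j}\int\abs{\ip{x,y}-s_{ij}}\,d\nu_i(x)\,d\nu_j(y).
\end{align*}
By \eqref{eq:transport},
\begin{equation}\label{eq:Bpos}
B_i(\nu_i)\geq\tfrac K2\KL(\nu_i\|\mu_i)\geq0.
\end{equation}
The point of this choice of $G$ is that its second sum is linear in each $\nu_i$ separately.

\begin{lem}\label{lem:reset}
Let $(\nu_1,\dots,\nu_k)$ minimize $G$, and suppose that the minimum $V$ is at most $K^4n/100$. Then, for all $i\neq j$:
\begin{enumerate}
\item[(a)] $\nu_i\leq\exp(9K^{-1}\sqrt{Vn})\,\mu_i$, and $\nu_i$ is $2K$-tame;
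\item[(b)] $\abs{\ip{a(\nu_i),a(\nu_j)}-s_{ij}}\leq C_0\sqrt n$;
\item[(c)] $B_i(\nu')\leq B_i(\nu_i)+\KL(\nu'\|\nu_i)+O(k\sqrt n)$ for every measure $\nu'$ on $A_i$.
\end{enumerate}
\end{lem}

\begin{proof}
With the other measures held fixed, $\nu_i$ minimizes $B_i(\nu)+\int h_i\,d\nu$, where
\[
h_i(x)=8\sum_{j\neq i}\int\abs{\ip{x,y}-s_{ij}}\,d\nu_j(y)\geq0.
\]
Lemma \ref{lem:gibbs} applies with $\pi=\mu_i|A_i$, $Y(x)=x-a(\mu_i)$ and $\kappa=1/(1+2K)$. It shows that $\nu_i$ is $2K$-spread. It also shows that, on $A_i$,
\[
\log\frac{\nu_i(x)}{\mu_i(x)}=\kappa\ip{v,x}-h_i(x)+\text{const},\qquad v=a(\nu_i)-a(\mu_i).
\]
The $\nu_i$-mean of the left side is $\KL(\nu_i\|\mu_i)$, which is at most $2V/K$ by \eqref{eq:Bpos}. We also have $\norm v^2\leq8V/K$ by \eqref{eq:transport}, and $\int h_i\,d\nu_i\leq V$. Subtracting the mean from both sides, we find
\[
\log\frac{\nu_i(x)}{\mu_i(x)}\leq\frac{2V}K+2\norm v\sqrt n+V\leq\frac9K\sqrt{Vn}\leq Kn.
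\]
This proves (a).

For (b), let $R,T$ refer to the pair $\nu_i,\nu_j$, and put $\xi=\ip{a(\nu_i),a(\nu_j)}-s_{ij}$. Replace the pair by $\nu_i^{l,w},\nu_j^{l,\pm w}$ and average over $l$ and $w$. By Lemma \ref{lem:tilt}, each of $B_i$ and $B_j$ increases by at most $1/4$. The $(i,j)$ term of the second sum changes by $\pm\frac2n\E[T\abs{\xi+R}]$, and all other terms of $G$ are unchanged. Since $G$ cannot decrease for either sign,
\[
\abs[\big]{\E[T\abs{\xi+R}]}\leq n/4.
\]
Suppose that $\xi\neq0$, and let $\sigma$ be its sign. Then
\[
0\leq\abs{\xi+R}-\sigma(\xi+R)\leq\frac{R^2}{2\abs\xi}.
\]
By (a), both measures are $\frac1{10}$-spread and have $D\leq n/20$. So Lemma \ref{lem:pair} gives
\[
\frac n4\geq\E T^2-\frac{\E[\abs TR^2]}{2\abs\xi}\geq\frac n2-\frac{C_0n^{3/2}}{4\abs\xi}.
\]
Hence $\abs\xi\leq C_0\sqrt n$.

Finally, (b) and Lemma \ref{lem:pair}(c) give $\int h_i\,d\nu_i=O(k\sqrt n)$. Since $h_i\geq0$, part (c) follows from Lemma \ref{lem:gibbs}(b).
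\end{proof}

The case of two measures upgrades Lemma \ref{lem:llt} to a statement about almost every point.

\begin{lem}\label{lem:degree}
Let $\mu,\nu$ be $(K_0/2)$-tame, and let $s\equiv n\pmod4$ be an integer with $\abs{s-\ip{a,b}}\leq C_0\sqrt n$. Then the set
\[
A=\bigl\{x\in\supp\mu:\ \nu\{y:\ip{x,y}=s\}<\exp(-n^{4/5})\bigr\}
\]
satisfies $\mu(A)<1/n$.
\end{lem}

\begin{proof}
Suppose that $\mu(A)\geq1/n$. Form $G$ with $K=K_0/2$, the measures $\mu,\nu$, the sets $A$ and $\supp\nu$, and the target $s$. By Lemma \ref{lem:pair}(c), $G(\mu|A,\nu)=O(\sqrt{n\log n})$.

Lemma \ref{lem:reset} therefore gives $K_0$-tame measures $\mu',\nu'$ whose overlap is within $C_0\sqrt n$ of $s$. The measure $\mu'$ is supported on $A$, and $\nu'\leq e^L\nu$ with $L=O(n^{3/4}\log^{1/4}n)$. By Lemma \ref{lem:llt} and the definition of $A$,
\[
\frac1n\leq(\mu'\otimes\nu')\{(x,y):\ip{x,y}=s\}\leq\exp(L-n^{4/5}).
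\]
This is false for large $n$.
\end{proof}

We can now choose the points one by one.

\begin{prop}\label{prop:exact}
Let $K=K_0/4$ and fix $0<q\leq K^2/200$. Let $F\subseteq Q$ consist of even points, with $\abs F\geq e^{-Kqn/8}2^n$. Let $2\leq k\leq n^{1/40}$, and let $s_{ij}=s_{ji}\equiv n\pmod4$ be integers with
\[
\sum_{1\leq i<j\leq k}\abs{s_{ij}-qn}\leq K^4n/1000.
\]
Then there are $x_1,\dots,x_k\in F$ with $\ip{x_i,x_j}=s_{ij}$ for all $i<j$.
\end{prop}

\begin{proof}
Take $\mu_1,\dots,\mu_k$ from Proposition \ref{prop:approx}, and let
\[
A_i^1=\{x:0<\mu_i(x)\leq e^{Kn}2^{-n}\}\subseteq F.
\]
The negative part of $\log(2^n\mu_i)$ has $\mu_i$-mean at most $1$. So its positive part has mean at most $D(\mu_i)+1\leq Kn/2$, and Markov's inequality gives $\mu_i(A_i^1)\geq1/2$.

Suppose that $x_1,\dots,x_{j-1}$ have been chosen. For $i\geq j$ put
\[
A_i^j=\{y\in A_i^1:\ip{x_p,y}=s_{pi}\text{ for all }p<j\}.
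\]
If these sets are nonempty, let $V_j$ be the minimum of $G$ formed with the measures $\mu_j,\dots,\mu_k$, the sets $A_j^j,\dots,A_k^j$, and the given targets. The reference measures $\mu_i$, and hence the functions $B_i$, are the same at every stage.

Evaluating $G$ at the measures $\mu_i|A_i^1$ and using Lemma \ref{lem:pair}(c), we get
\begin{equation}\label{eq:V1}
V_1\leq8K^4n/1000+O(k^2n^{15/16}).
\end{equation}
We claim that if $j<k$ and $V_j\leq K^4n/100$, then $x_j\in A_j^j$ can be chosen so that the sets $A_i^{j+1}$ are nonempty and
\begin{equation}\label{eq:Vstep}
V_{j+1}\leq V_j+O(k^2n^{9/10}).
\end{equation}

Let $\nu_j,\dots,\nu_k$ attain $V_j$. By Lemma \ref{lem:reset}, these measures are $(K_0/2)$-tame and their overlaps are within $C_0\sqrt n$ of the targets. Apply Lemma \ref{lem:degree} to each pair $\nu_j,\nu_i$. Since $k<n$, there is $x_j\in A_j^j$ such that
\[
\nu_i(A_i^{j+1})\geq\exp(-n^{4/5})\qquad\text{for all }i>j.
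\]
Put $\nu_i'=\nu_i|A_i^{j+1}$. By Lemma \ref{lem:reset}(c), $B_i(\nu_i')\leq B_i(\nu_i)+n^{4/5}+O(k\sqrt n)$. By Lemma \ref{lem:pair}(c), each integral in $G(\nu_{j+1}',\dots,\nu_k')$ is at most $C_0\sqrt n+7n^{9/10}$. All terms of $G$ are nonnegative, so $\sum_{i>j}B_i(\nu_i)\leq V_j$. Together these estimates prove \eqref{eq:Vstep}.

Both $k^2n^{15/16}$ and $k^3n^{9/10}$ are $o(n)$. Hence \eqref{eq:V1} and \eqref{eq:Vstep} keep $V_j$ below $K^4n/100$ at every stage. We thus reach a nonempty set $A_k^k$, and any of its points serves as $x_k$.
\end{proof}

It remains to pass to a subcube of the right dimension.

\begin{proof}[Proof of Theorem \ref{thm:cube}]
Identify $\{0,1\}^n$ with $Q$. Put $K=K_0/4$ and
\[
q=\min\Bigl\{2\gamma,\frac{K^2}{200}\Bigr\},\qquad
\varepsilon=\gamma\min\Bigl\{\frac{Kq}{16},\frac{K^4}{4000}\Bigr\},\qquad
m=\Bigl\lfloor\frac{2d}{1-q}\Bigr\rfloor.
\]
Then $\gamma n\leq m\leq n$. The density of $F$ is at least $e^{-\varepsilon n}$, and the same is true in some subcube obtained by fixing $n-m$ coordinates. After changing the sign of one coordinate if necessary, at least half of the points of $F$ in this subcube are even as elements of $\{-1,1\}^m$. These points have density at least $e^{-Kqm/8}$.

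The integers $s_{ij}=m-2d_{ij}$ are congruent to $m$ modulo $4$, and
\[
\sum_{i<j}\abs{s_{ij}-qm}\leq2\varepsilon n+k^2\leq K^4m/1000.
\]
Finally, $k\leq n^{1/50}\leq m^{1/40}$ for large $n$. Proposition \ref{prop:exact}, applied in dimension $m$, gives the required points.
\end{proof}

\section{The proof of Theorem \ref{thm:upper}}

As in \cite{LR} and \cite{Pro}, we cover space by families of small, well separated cells. We place the centers at random, and we separate two neighboring cells by removing only the slab halfway between their centers.

\subsection{Cutting out slabs separates the cells}

Let $Z\subset\R^n$ be discrete and let $r,s>0$. For $u\in\R^n$ put
\[
C_s(u)=\bigl\{z\neq0:\norm z\leq s+2\ip{u,z/\norm z}\bigr\}.
\]
The \emph{$(r,s)$-cell} of $c\in Z$ is the set of points $x$ such that $\norm{x-c}\leq r$ and $c+C_s(x-c)$ contains no point of $Z$. We write $\omega_n$ for the volume of the unit ball of $\R^n$.

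\begin{lem}\label{lem:cells}
Points in the $(r,s)$-cells of two different centers are at distance greater than $s$. Moreover, if $\norm u\leq r$, then $C_s(u)$ has volume at most
\[
v=2(s+2r)\,\omega_{n-1}\bigl(r\beta(s/r)\bigr)^{n-1}.
\]
\end{lem}

\begin{proof}
Let $x,x'$ lie in the cells of $c\neq c'$. Write $c'-c=\lambda e$ with $\lambda>0$ and $\norm e=1$. By definition, both $\ip{x-c,e}$ and $\ip{x'-c',-e}$ are less than $(\lambda-s)/2$. Hence $\ip{x'-x,e}>s$.

Now take an axis through the origin in the direction of $u$ (any axis if $u=0$). A point of $C_s(u)$ at angle $\theta$ to this axis has norm at most $s+2r$. Its distance from the axis is at most $(s+2\norm u\cos\theta)\sin\theta\leq r\beta(s/r)$. So $C_s(u)$ lies in a cylinder of volume $v$.
\end{proof}

\subsection{Few random families of cells cover the space}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
Write $\rho=\rho(X)$ and $\ell=\ell(X)$, and fix $0<\eta<\rho/2$.

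We first observe that there is $\delta>0$, independent of $n$, with the following property. There is no copy $X'$ of $X$ and point $c$ such that the numbers $\norm{x-c}^2$, $x\in X'$, lie in a subinterval of $[0,(\rho-\eta)^2]$ of length $\delta$. Indeed, any such configuration is isometric to one in $\R^{\abs X}$. If it existed for every $\delta$, compactness would give a sphere through $X$ of radius at most $\rho-\eta$.

Put $r=\rho-2\eta$, $s=\ell+2\eta$ and $L=3(s+2r)$, and let $v$ be as in Lemma \ref{lem:cells}. Choose $M=\lceil L^n/(2v)\rceil$ independent uniform points of $[0,L)^n$, and let $Z$ consist of all their translates by $L\mathbb Z^n$.

Fix $y\in\R^n$. A given one of the $M$ points has a translate $c$ within distance $r$ of $y$ with probability $\omega_nr^n/L^n$. Its other translates then lie outside $c+C_s(y-c)$. The conditional probability that a translate of one of the other $M-1$ points lies in this set is at most $(M-1)v/L^n\leq1/2$. Since the cells are disjoint, $y$ belongs to some $(r,s)$-cell with probability at least
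\[
p=\frac{\omega_nr^n}{4v}\geq\frac r{8n(s+2r)}\,\beta(s/r)^{-(n-1)}.
\]
Here we used $\omega_n\geq\omega_{n-1}/n$.

Take an $L\mathbb Z^n$-periodic $\eta$-net of $\R^n$ with $\exp(O_{X,\eta}(n\log n))$ points in each period. By the union bound, there are sets $Z_1,\dots,Z_m$ of the above form, with $m=O_{X,\eta}(p^{-1}n\log n)$, whose $(r,s)$-cells cover the net. Every point within distance $\eta$ of an $(r,s)$-cell lies in the $(\rho-\eta,\ell)$-cell of the same center. So the $(\rho-\eta,\ell)$-cells of $Z_1,\dots,Z_m$ cover $\R^n$.

Color $x\in\R^n$ by the pair $(j,\lfloor\norm{x-c}^2/\delta\rfloor)$, where $j$ is the least index such that $x$ lies in the $(\rho-\eta,\ell)$-cell of some $c\in Z_j$. By Lemma \ref{lem:cells} and the definition of $\ell$, a monochromatic copy of $X$ would lie in a single cell. This is excluded by the choice of $\delta$. Hence
\[
\chi(\R^n,X)=O_{X,\eta}\Bigl(n^2\log n\cdot\beta\Bigl(\frac{\ell+2\eta}{\rho-2\eta}\Bigr)^n\Bigr).
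\]
Since $\beta$ is continuous and $\eta$ is arbitrarily small, the bound follows. For two points we have $\ell/\rho=2$, and $\beta(2)=3\sqrt3/2$, attained at $\theta=\pi/3$.
\end{proof}

\end{document}
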